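\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\kk}{\mathbf k}
\newcommand{\Gra}{\mathrm{Gra}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Arg}{Arg}

\begin{document}

\title[Formality and deformation quantization]{Formality and deformation quantization over $\mathbb{Z}/p^n\mathbb{Z}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a formality morphism for Hochschild cochains whose coefficients lie in $\QQ_p$ and have
denominators so small that the Planck constant may be set equal to $p$. Let $X$ be an affine variety
with \'etale coordinates over a perfect field of characteristic $p\geq 7$. We deduce that the noncommutative
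liftings of $\OO_X$ to Witt vectors of any length are classified by Poisson structures. We also show that
in degrees at most $p-5$, the Hochschild cohomology of a quantization modulo a power of $p$ is isomorphic
to Poisson cohomology, compatibly with products.
\end{abstract}

\maketitle

Throughout, $\kk$ is a perfect field of odd characteristic $p$. We write $W$ for its ring of Witt vectors,
and put $W_N=W/p^NW$ and $W_\infty=W$. Fix an affine variety $X$ over $\kk$ with an \'etale map
$(x_1,\dots,x_d):X\to\mathbb A^d$. Affine spaces and tori are examples, and every smooth variety is covered by such $X$.
Let $\OO$ be the $p$-adically complete lift of $\OO_X$ which is \'etale over $W[x_1,\dots,x_d]$ modulo each power of $p$.
Put $\OO_N=\OO\otimes_WW_N$.

By a \emph{lifting} of $\OO_X$ over $W_N$ we mean a flat, $p$-adically complete, associative $W_N$-algebra $A$
with an identification $A/pA=\OO_X$. For $N\geq 2$ the formula $\frac1p[a,b]\bmod p$ defines a bracket on $\OO_X$,
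and $A$ is called a \emph{quantization} of this bracket. The classical counterpart of a lifting is a Poisson
structure on $\OO_N$ which is divisible by $p$. Isomorphisms, both of liftings and of Poisson structures,
are required to be the identity modulo $p$.

The main result is Kontsevich's theorem with $p$ in place of the Planck constant.

\begin{theorem}\label{main}
Let $p\geq 7$ and $1\leq N\leq\infty$. There is a bijection $\gamma\mapsto A_\gamma$ from isomorphism classes
of Poisson structures on $\OO_N$ divisible by $p$ to isomorphism classes of liftings of $\OO_X$ over $W_N$.
It commutes with reduction modulo powers of $p$. For $N\geq 2$, the algebra $A_\gamma$ is a quantization of $\gamma/p\bmod p$.
\end{theorem}

Let $T^m$ be the module of $m$-vector fields on $\OO$, and let $H^*_\gamma(\OO_N)$ be the cohomology of
$T^*/p^NT^*$ with the differential $[\gamma,-]$. Hochschild cohomology is taken over $W_N$.

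\begin{theorem}\label{cohomology}
Let $p\geq 7$, let $A=A_\gamma$ be a lifting over $W$, and let $N<\infty$. There are isomorphisms
$$HH^i(A/p^NA)\simeq H^i_\gamma(\OO_N),\qquad i\leq p-5,$$
which respect products in this range. In particular, the center of $A/p^NA$ is isomorphic as a ring to the
Poisson center of $(\OO_N,\gamma)$.
\end{theorem}

Both theorems follow from a formality theorem with a bound on denominators. To state it, write
$T^*=\OO[\theta_1,\dots,\theta_d]$ with $\deg\theta_a=1$, and let $C^m$ be the module of $W$-multilinear maps $\OO^m\to\OO$.
Denote by $H:T^m\to\frac1{m!}C^m$ the Hochschild--Kostant--Rosenberg map. Signs are fixed so that $H$
respects products and brackets on cohomology, and a bivector $\gamma$ is identified with the bracket $2H(\gamma)$.

A \emph{graph of type} $(n,m)$ has $n$ aerial vertices, $m$ ground vertices, and an ordered set of distinct edges,
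each going from an aerial vertex to a different vertex. As in \cite{K}, such a graph $\Gamma$ defines a cochain
$B_\Gamma(\gamma_1,\dots,\gamma_n)\in C^m$. One places the $\gamma_i\in T^*$ at the aerial vertices and the arguments
at the ground vertices, applies $\sum_a\partial_{\theta_a}^{(i)}\partial_{x_a}^{(j)}$ for each edge $i\to j$,
multiplies, and sets $\theta=0$.

\begin{theorem}\label{formality}
Let $p$ be odd and put $c=\frac{3p-2}{(p-1)^2}$. There are numbers $w_\Gamma\in\QQ_p$, independent of $X$ and indexed by
the graphs of type $(n,m)$ with $n\geq 1$ and $2n+m-2$ edges, such that
$$v_p(w_\Gamma)\geq -c\,(n-1)-\frac{\max(m-1,0)}{p-1}$$
and the following holds. Let $\mu_0$ be the product of $\OO$. Then the series
$$\mu(\gamma)=\mu_0+\sum_\Gamma w_\Gamma B_\Gamma(\gamma,\dots,\gamma)$$
has linear term $H$ and satisfies
\begin{equation}\label{Linf}
[\mu(\gamma),\mu(\gamma)]=\mu'_\gamma([\gamma,\gamma]).
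\end{equation}
\end{theorem}

Here $\mu'_\gamma$ is the derivative of $\mu$ at $\gamma$. The identity holds order by order, for $\gamma$ any element of total
degree $2$ in the tensor product of $T^*$ with a graded commutative $\QQ_p$-algebra. In other words, $\mu$ is the generating
series of an $L_\infty$-morphism.

For quantizations over Witt vectors, the center was computed by Stewart and Vologodsky \cite{SV}, and the Hochschild cohomology by
Tikaradze \cite{Ti}. These papers start from a given quantization whose bracket is symplectic, at least generically.
Theorem \ref{main} says which quantizations exist, and Theorem \ref{cohomology} allows any bracket. On the other hand,
\cite{Ti} covers Azumaya algebras, all odd $p$, all degrees, and varieties without \'etale coordinates, which we do not.
Symplectic varieties in equal characteristic $p$ are treated in \cite{BK}.
In characteristic zero, with a formal parameter, the three theorems above are due to Kontsevich \cite{K}, without the bound.
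His coefficients are expressed through multiple zeta values in \cite{BPP}. Rational coefficients exist by \cite{Ta,Do},
but we know of no earlier bound on their denominators.

We use Kontsevich's configuration spaces and angle functions, in the operadic form of \cite{KS,W}, and replace his integrals by volumes
of lattice simplices. This costs only factorials, as in Cartan's theory of forms with divided powers \cite{C}.
As with other changes of the propagator \cite{M}, the Schouten bracket then acquires higher corrections, and we remove them by a Galois
symmetry. The use of Grothendieck--Teichm\"uller elements to prove formality comes from \cite{P,BH}. Their use to bound denominators comes from
\cite{APS}, where it is applied to Drinfeld associators.

\medskip

We begin with some notation. Our operads $P$ are differential graded, torsion free, and have two colors.
The operations with aerial output have $n\geq1$ aerial inputs and form $P(n)$, where $P(1)$ is spanned by the identity.
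The operations with ground output have $n$ aerial and $m$ ground inputs, $2n+m\geq 2$, and form $P(n,m)$.
Only aerial inputs are permuted. Take coinvariants and put
$$F(P)=\prod_{n}P(n)_{S_n},\qquad F^o(P)=\prod_{n,m}P(n,m)_{S_n}.$$
We regard an operation $a$ as the expression $a(\gamma,\dots,\gamma)$ in a symbol $\gamma$ of degree $2$, and call $n$ its order.
If $a$ has homological degree $k$, this expression has degree $2n-k$ in $F(P)$ and $2n+m-k$ in $F^o(P)$.
Thus $F(P)$ is the completed free algebra on $\gamma$. Insertion into ground inputs, with Gerstenhaber's signs, defines a
product $\circ$ on $F^o(P)$.

For $Q\in F(P)$, let $\partial_Q$ be the derivation $\gamma\mapsto Q$. For $g\in F(P)$ of degree $2$ with invertible linear
coefficient, let $\phi_g$ be the automorphism $\gamma\mapsto g$. Both act on $F(P)$, and they act on $F^o(P)$ compatibly with $\circ$.
Denote the differential of $P$ by $\delta$. We will solve the equations
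\begin{equation}\label{MC}
(\delta+\partial_Q)^2=0,\qquad (\delta+\partial_Q)U+U\circ U=0,
\end{equation}
where $Q=\sum_{n\geq2}Q_n\in F(P)$ has degree $3$ and $U=\sum U_{n,m}\in F^o(P)$ has degree $2$.
So $Q_n$ and $U_{n,m}$ have homological degrees $2n-3$ and $2n+m-2$.

Two operads will be needed. The first is the operad of graphs $\Gra$, which has zero differential.
Its component on a given set of vertices is the exterior algebra $\Lambda^*(\QQ_p^E)$, where $E$ is the set of possible edges.
When one graph is inserted into a vertex of another, each edge of the outer graph is replaced by the sum of all edges lying over it.
The operators $B_\Gamma$, together with their analogues with aerial output (in which $\theta$ is not set to zero), define an action
of $\Gra$ on the pair $(T^*[1/p],\OO[1/p])$. For an element $a$ of $F(\Gra)$ or $F^o(\Gra)$, the inequality $v_p(a)\geq r$ will mean that $a$ is
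represented by a combination of graphs whose coefficients have valuation at least $r$. These bounds add under composition.

The second operad comes from the compactified configuration spaces of \cite[Section 5]{K}. The space $\overline C_n$
parametrizes $n$ points in the plane. The space $\overline C_{n,m}$ parametrizes $n$ points in the upper half-plane
and $m$ points, in increasing order, on the real line. The inclusions of boundary strata make these spaces an operad.
Each of them is connected and carries a free action of $S_n$, and the quotient is a $K(B_n,1)$ for the braid group $B_n$.
For each possible edge $i\to j$, the angle
$$\varphi_{ij}=\frac1{2\pi}\Arg\frac{z_j-z_i}{z_j-\bar z_i}\in\mathbb R/\ZZ$$
extends continuously to $\overline C_{n,m}$. On $\overline C_n$ put $\varphi_{ij}=\frac1{2\pi}\Arg(z_j-z_i)-\frac14$.

Under composition the angles behave as follows \cite[Section 6]{K}. If $i$ and $j$ both belong to the inserted configuration,
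then $\varphi_{ij}$ is their angle there. Otherwise it is the angle between their images in the outer configuration,
and it is zero if the image of $i$ is a ground point.

As base points in $\overline C_n$ we take the iterated compositions, with all labelings, of the horizontal pair $(0,1)\in\overline C_2$.
As base points in $\overline C_{n,m}$ we take all points whose angles lie in $\frac14\ZZ/\ZZ$. These sets are closed under
composition. They are nonempty, since we can compose the points $\overline C_{1,0}$ and $\overline C_{0,2}$.
Let $\mathcal G(n)$ and $\mathcal G(n,m)$ be the fundamental groupoids on these base points. The $\mathcal G(n)$ form the operad of
parenthesized braids. From now on, $P$ denotes the normalized chains on the nerves of all these groupoids, with coefficients in $\ZZ_p$.
It is an operad by means of the shuffle map.

To a morphism $g$ of $\mathcal G$ we attach the vector $\ell(g)\in(\frac14\ZZ)^E\subset\ZZ_p^E$ of total changes of the angles
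along $g$. Define
$$I[g_1|\cdots|g_k]=\frac1{k!}\,\ell(g_1)\wedge\cdots\wedge\ell(g_k).$$

\begin{lemma}\label{volume}
The map $I:P\to\Gra$ is a morphism of differential graded operads. If $a$ is a $k$-chain, then $v_p(Ia)\geq-v_p(k!)$.
\end{lemma}

\begin{proof}
The bound and the $S_n$-equivariance are clear. The function $\ell$ is additive and $I$ is multilinear in its values,
so the sum defining $I\delta$ telescopes to zero.

By the rule for angles, the vector of an operadic composition of morphisms $g,g'$ is $\lambda\ell(g)+\lambda'\ell(g')$.
Here $\lambda$ sends an edge to the sum of the edges over it, and $\lambda'$ is the inclusion. These are the maps which define composition
in $\Gra$. In the shuffle product of a $k$-simplex and an $l$-simplex, all $\binom{k+l}{k}$ signed terms give the same wedge product.
Since $\binom{k+l}{k}/(k+l)!=1/(k!\,l!)$, the map $I$ respects composition.
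\end{proof}

Recall from \cite{A} that
\begin{equation}\label{braid}
H_k(B_n,\ZZ)=0\quad\text{for }k\geq\max(n,1),\qquad H_2(B_3,\ZZ)=0.
\end{equation}
The complexes $P(n)_{S_n}$ and $P(n,m)_{S_n}$ both compute $H_*(B_n,\ZZ_p)$.

\begin{lemma}\label{chains}
The equations \eqref{MC} have a solution in $P$ in which $Q_2$ is a half-turn and $U_{0,2}$, $U_{1,0}$ are the points
$\overline C_{0,2}$, $\overline C_{1,0}$.
\end{lemma}

\begin{proof}
Let $Q_2$ be a half-turn, with direction to be chosen below. It is a cycle in the coinvariants.
We construct $Q_n$ by induction on $n$, and then $U_{n,m}$ by induction on $2n+m$. At each step \eqref{MC} prescribes
the boundary of the new chain in terms of the earlier ones. The prescribed chain is a cycle, by the earlier equations and the
Jacobi identity. We must show that its homology class vanishes.

For $Q_n$ with $n\geq 3$, the class lies in $H_{2n-4}(B_n,\ZZ_p)$, which is zero by \eqref{braid}. For $U_{n,m}$ it lies in $H_{2n+m-3}(B_n,\ZZ_p)$.
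This group is zero unless $(n,m)$ is $(0,3)$, $(1,1)$ or $(2,0)$.

In the first two cases $\overline C_{n,m}$ is an interval and the cycle is the difference of its endpoints. We take for $U_{n,m}$ the
path joining them. In the last case the cycle is $\pm\partial_{Q_2}U_{1,0}\pm U_{1,1}\circ U_{1,0}$. Its first term is a half-turn of two
infinitely close points. In its second term one point passes under the other, along the real line. Each term represents a generator of
$H_1(B_2,\ZZ)=\ZZ$, so they cancel for one of the two directions of $Q_2$.
\end{proof}

Fix such a solution and put $q=IQ$. Both angles of a pair of points change by the same amount $\pm\frac12$ under a half-turn.
Hence $q_2=\pm\frac12[\gamma,\gamma]$. It remains to remove the terms $q_n$ with $n\geq 3$.

Let $u$ be a topological generator of $\ZZ_p^\times$, and let $\widehat{\mathcal G}(n)$ be the pro-$p$ completion of $\mathcal G(n)$.
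We use two known facts about these groupoids.

First, the operad $\widehat{\mathcal G}$ has a continuous automorphism $\sigma$ with the following properties. It fixes the objects. It multiplies the
half-turn by the $\frac{u-1}2$-th power of the full turn. It multiplies the associativity morphism by an element of the closed
commutator subgroup. Indeed, $\mathrm{Gal}(\overline\QQ/\QQ)$ acts on profinite parenthesized braids through the
Grothendieck--Teichm\"uller group \cite{Dr,Ih,H}, and we take an element whose $p$-adic cyclotomic character is $u$.

Second, the pure braid group and its pro-$p$ completion have the same cohomology with coefficients in $\mathbb F_p$ (see \cite{BH}).
This holds because the group is an iterated semidirect product of free groups, with trivial actions on their abelianizations.

\begin{lemma}\label{galois}
There is an element $t=u\gamma+\sum_{n\geq2}t_n\in F(\Gra)$ of degree $2$ such that
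$$\phi_t\,\partial_q\,\phi_t^{-1}=u\,\partial_q,\qquad v_p(t_n)\geq-\frac{2(n-1)}{p-1}.$$
\end{lemma}

\begin{proof}
Let $\widehat P(n)$ be the completed normalized chains on the nerve of $\widehat{\mathcal G}(n)$. By the second fact and the
Hochschild--Serre spectral sequence, $\widehat P(n)_{S_n}$ still has homology $H_*(B_n,\ZZ_p)$.
The maps $\ell$ and $I$ extend by continuity, and Lemma \ref{volume} remains true.

We have $\ell\sigma=u\ell$. It suffices to check this on the two generators of parenthesized braids. It is clear on the half-turn,
and both sides vanish on the associativity morphism. Therefore $I\sigma=u^kI$ on $k$-chains.

Put $S=\phi_{u\gamma}$ and $Q'=\sum_nu^{1-n}\sigma(Q_n)$. Then $\delta+\partial_{Q'}=S^{-1}(\delta+\partial_{\sigma Q})S$
has square zero, and
$$I(Q'_n)=u^{1-n}u^{2n-3}q_n=u^{n-2}q_n.$$
The last equality says that $\partial_{IQ'}=u^{-1}S\partial_qS^{-1}$.

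We claim that there is $g=\gamma+\sum_{n\geq2}g_n\in F(\widehat P)$ with
$$\phi_g(\delta+\partial_{Q'})\phi_g^{-1}=\delta+\partial_Q.$$
Suppose that, after such a conjugation, $Q'$ and $Q$ agree in orders less than $n$. Then $Q'_n-Q_n$ is a cycle of degree $2n-3$.
For $n\geq3$ it is a boundary by \eqref{braid}. For $n=2$ it is a boundary because $I(Q'_2)=q_2$ and $I$ is injective on
$H_1(B_2,\ZZ_p)=\ZZ_p$. Write $Q'_n-Q_n=\delta a$. Conjugation by $\phi_{\gamma+a}$ subtracts $\delta a$ from $Q'_n$ and does not change
the lower orders. These conjugations converge, which proves the claim.

Applying $I$, we get $\phi_{Ig}S\,\partial_q\,(\phi_{Ig}S)^{-1}=u\partial_q$. So we may take $t=u\,Ig$.
The bound follows from Lemma \ref{volume}, since $g_n$ is a $(2n-2)$-chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formality}]
We conjugate $\phi_t$ to $S=\phi_{u\gamma}$. For $h=\gamma+\sum_{n\geq 2}h_n\in F(\Gra)$ of degree $2$, the equation $\phi_h\phi_t=S\phi_h$ reads
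$t(h(\gamma))=h(u\gamma)$. Put $h_1=\gamma$ and choose representatives of the $t_k$. Then the equation becomes
$$(u^n-u)\,h_n=\sum_{k\geq2}\ \sum_{n_1+\dots+n_k=n}t_k(h_{n_1},\dots,h_{n_k}),$$
and this determines $h$.

To bound $h_n$, put
$$b(j)=\sum_{i=1}^jv_p(u^i-1)=\sum_{s\geq0}\Big\lfloor\frac j{(p-1)p^s}\Big\rfloor\leq\frac{pj}{(p-1)^2}.$$
This function is nondecreasing, and $b(i)+b(j)\leq b(i+j)$. In the recursion we have $\sum(n_i-1)=n-k\leq n-2$. Hence
$$v_p(u^n-u)+\sum_i b(n_i-1)\leq b(n-1).$$
By induction and Lemma \ref{galois},
\begin{equation}\label{hbound}
v_p(h_n)\geq-\frac{2(n-1)}{p-1}-b(n-1)\geq-c\,(n-1).
\end{equation}

Write $\phi_h\partial_q\phi_h^{-1}=\partial_r$, so that $r_2=q_2$. By Lemma \ref{galois} we have $S\partial_rS^{-1}=u\partial_r$,
that is, $u^{n-1}r_n=ur_n$. Since $u$ is not a root of unity, $r=q_2$. Therefore $\mu=\phi_h(IU)$ satisfies
$$\partial_{q_2}\mu+\mu\circ\mu=0.$$
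After replacing $\gamma$ by $-\gamma$ if necessary, this is \eqref{Linf}.

A graph without aerial vertices has no edges, so the term of order $0$ in $\mu$ is $\mu_0$. For $n\geq1$, the component of type $(n,m)$ is a sum of terms
$(IU_{k,m})(h_{n_1},\dots,h_{n_k})$ with $\sum n_i=n$. Since $v_p(j!)\leq\frac{j-1}{p-1}$ for $j\geq1$, Lemma \ref{volume} gives
$$v_p(IU_{k,m})\geq-\frac{2(k-1)+\max(m-1,0)}{p-1}.$$
Together with \eqref{hbound}, this is the required bound.

It remains to find the linear term. Up to the order of its edges, there is only one graph of type $(1,m)$ with $m$ edges. So the linear term equals
$\lambda_mH$ on $T^m$ for some $\lambda_m\in\QQ_p$, and $\lambda_0=\pm1$. By \eqref{Linf} it respects brackets on cohomology, and so does $H$.
Bracketing an $m$-vector field with a function on a large affine space gives $\lambda_m\lambda_0=\lambda_{m-1}$. Thus
$\lambda_m=\lambda_0^{m-1}$. Multiplication of $T^m$ by these signs is an automorphism of the Schouten bracket.
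Composing $\mu$ with it makes the linear term equal to $H$, and changes the $w_\Gamma$ only by signs.
\end{proof}

Now let $p\geq7$. Since $c<\frac4{p-1}$, a graph with $n\geq2$ and $m\leq p-4$ satisfies
$$v_p(p^{n-1}w_\Gamma)\geq(1-c)(n-1)-\frac{p-5}{p-1}>0.$$
For such graphs the numbers $p^{n-2}w_\Gamma$ therefore lie in $\ZZ_p$, and they tend to zero as $n$ grows.
Let $\gamma\in pT^2$. It follows that $\mu(\gamma)$ converges in $C^2$. The derivatives $\mu'_\gamma$ and $\mu''_\gamma$ also converge,
and they are integral, whenever their values have degree at most $p-4$. This range includes degree $3$. In this range we have
\begin{equation}\label{approx}
\mu'_\gamma\equiv H \bmod p,\qquad \mu(\gamma+p^j\eta)\equiv\mu(\gamma)+p^jH(\eta)\bmod p^{j+1}
\end{equation}
for $\eta\in T^2$ and $j\geq1$. Differentiating \eqref{Linf} in the direction of $\eta\in T^*$, we also get
\begin{equation}\label{tangent}
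[\mu(\gamma),\mu'_\gamma(\eta)]=\mu'_\gamma([\gamma,\eta])\pm\tfrac12\mu''_\gamma([\gamma,\gamma],\eta).
\end{equation}

The module $\OO$ is the completion of a free $W$-module, so $C^*/p^NC^*$ consists of all multilinear cochains on $\OO_N$.
We will use the Hochschild--Kostant--Rosenberg theorem in the following form: $H$ induces an isomorphism $T^m/pT^m\simeq HH^m(\OO_X)$ for $m<p$.
Every lifting over $W_N$ is isomorphic to $\OO_N$ as a module, and an associative deformation of a unital algebra has a unit.
So the isomorphism classes of liftings are the orbits of the group $1+pC^1$ on the associative products on $\OO_N$
congruent to $\mu_0$ modulo $p$. For $N=\infty$, congruences modulo $p^N$ mean equalities.

\begin{lemma}\label{gauge}
Let $\gamma\in pT^2$ satisfy $[\gamma,\gamma]\equiv0\bmod p^N$. Let $\xi\in T^1$ and $j\geq1$. Then there is $g\in C^1$ such that
$$g\equiv1+p^jH(\xi)\bmod p^{j+1},\qquad g\cdot\mu(\gamma)\equiv\mu(e^{p^j\ad\xi}\gamma)\bmod p^N.$$
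\end{lemma}

\begin{proof}
We work with divided power series $\sum_k a_ks^k/k!$ whose coefficients $a_k$ lie in $T^*$ or $C^*$.
They are preserved by multilinear operations, and they converge at $s=p^j$. Put
$\gamma_s=e^{s\ad\xi}\gamma$ and $a_s=\mu'_{\gamma_s}(\xi)$. We have $[\gamma_s,\gamma_s]\equiv0\bmod p^N$, so \eqref{tangent} gives
$$\frac d{ds}\mu(\gamma_s)\equiv[a_s,\mu(\gamma_s)]\bmod p^N.$$
The equation $\frac d{ds}g_s=a_sg_s$ with $g_0=1$ has a solution in divided power series. The series $g_s^{-1}\cdot\mu(\gamma_s)$ has zero
derivative modulo $p^N$, so it is constant modulo $p^N$. Now set $s=p^j$, and note that $p^{j+1}$ divides $p^{jk}/k!$ for $k\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Represent a Poisson structure on $\OO_N$ by $\gamma\in pT^2$ with $[\gamma,\gamma]\equiv0\bmod p^N$, and let $A_\gamma$ be $\OO_N$ with
the product $\mu(\gamma)$. It is associative by \eqref{Linf}. By \eqref{approx}, it does not depend on the representative, and its
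commutator is $\gamma$ modulo $p^2$. An automorphism of $\OO_N$ which is the identity modulo $p$ lifts to $\OO$ by \'etaleness. Taking the
logarithm, we see that it has the form $e^{p\xi}$ with $\xi\in T^1$. So by Lemma \ref{gauge} the map is defined on isomorphism classes.
We prove that it is bijective by successive approximation, as in \cite{GM}.

For surjectivity, let $\nu$ be the product of a lifting. Suppose that for some $1\leq j<N$ we have found $\gamma\in pT^2$ with
$$[\gamma,\gamma]\equiv0\bmod p^j,\qquad \nu=\mu(\gamma)+p^j\beta.$$
For $j=1$ we take $\gamma=0$. The associativity of $\nu$, together with \eqref{Linf} and \eqref{approx}, gives
$$H(p^{-j}[\gamma,\gamma])+2[\mu_0,\beta]\equiv0\bmod p.$$
Since $H$ is injective on cohomology in degree $3$, we get $[\gamma,\gamma]\equiv0\bmod p^{j+1}$. Then $\beta$ is a cocycle modulo $p$,
and we may write $\beta\equiv H(\eta)+[a,\mu_0]\bmod p$ with $\eta\in T^2$ and $a\in C^1$. Replace $\gamma$ by $\gamma+p^j\eta$
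and $\nu$ by $(1-p^ja)\cdot\nu$. Now the hypothesis holds for $j+1$. The process ends if $N<\infty$ and converges if $N=\infty$.

For injectivity, let $\gamma,\tilde\gamma$ be Poisson structures with $g\cdot\mu(\gamma)\equiv\mu(\tilde\gamma)\bmod p^N$.
Suppose that for some $1\leq j<N$ we have $g=1+p^ja$ and $\tilde\gamma=\gamma+p^j\eta$. This holds for $j=1$.
By \eqref{approx}, $H(\eta)\equiv[a,\mu_0]\bmod p$. Hence $\eta\equiv0\bmod p$, and $a\equiv H(\xi)\bmod p$ for some $\xi\in T^1$.
Let $g_\xi$ be the element given by Lemma \ref{gauge}. Replace $\gamma$ by the isomorphic structure $e^{p^j\ad\xi}\gamma$, and replace $g$ by $gg_\xi^{-1}$.
Since $p$ divides $\gamma$, this does not change $\gamma$ modulo $p^{j+1}$. So the hypothesis holds for $j+1$.
Again the process ends or converges, and $\gamma$ is isomorphic to $\tilde\gamma$.
\end{proof}

\begin{cor}\label{existence}
Let $p\geq7$ and $3\leq N<\infty$. A Poisson bracket on $X$ has a quantization over $W_N$ if and only if it lifts to a Poisson bracket on $\OO_{N-2}$.
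It has a quantization over $W$ if and only if it lifts to a Poisson bracket on $\OO$.
\end{cor}

\begin{proof}
Write $\gamma=p\pi$ in Theorem \ref{main}. The condition $[\gamma,\gamma]\equiv0\bmod p^N$ is equivalent to $[\pi,\pi]\equiv0\bmod p^{N-2}$.
\end{proof}

The condition can fail for symplectic brackets. On $\mathbb A^4$ over $\kk$, the form
$$\omega=dx_1\wedge dx_2+dx_3\wedge dx_4+x_4^p(x_1x_3)^{p-1}dx_1\wedge dx_3$$
is closed and has Pfaffian $1$. The differential of any lift of $\omega$ modulo $p^2$ is $p$ times the sum of
$(x_1x_3x_4)^{p-1}dx_1\wedge dx_3\wedge dx_4$ and an exact form, and this sum is never zero. So $\omega$ has a quantization over $W_3$ and none over $W_4$.

Next we turn to Hochschild cohomology.

\begin{proof}[Proof of Theorem \ref{cohomology}]
Put $A_N=A/p^NA$ and $M=p-4$. Consider the complexes $(T^*/p^N,[\gamma,-])$ and $(C^*/p^N,[\mu(\gamma),-])$, and discard their terms
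of degree greater than $M$. Since $[\gamma,\gamma]=0$, equation \eqref{tangent} shows that $\mu'_\gamma$ is a map between the truncated complexes.
Modulo $p$ it is $H$, which is bijective on cohomology in degrees less than $M$ and injective in degree $M$.
So its cone is acyclic in degrees less than $M$, first modulo $p$ and then, by flatness, modulo $p^N$. We obtain isomorphisms
$$\Phi:H^i_\gamma(\OO_N)\to HH^i(A_N),\qquad i\leq p-5.$$

Differentiating \eqref{Linf} twice shows that $\mu'_\gamma([\eta_1,\eta_2])-[\mu'_\gamma(\eta_1),\mu'_\gamma(\eta_2)]$ is a signed sum of
$$[\mu(\gamma),\mu''_\gamma(\eta_1,\eta_2)],\qquad\mu''_\gamma([\gamma,\eta_1],\eta_2),\qquad\mu''_\gamma(\eta_1,[\gamma,\eta_2]).$$
Hence $\mu'_\gamma$ respects the bracket of two cocycles modulo $p^N$ up to a coboundary, provided that the cocycles and their bracket have degree at most $M$.

To treat products we express them through brackets. Apply the above to $X\times\mathbb A^2$, with the same $\gamma$.
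Let $y_1,y_2$ be the new coordinates and put $\xi_i=\partial/\partial y_i$. The corresponding lifting is $A_N[y_1,y_2]$. The K\"unneth formula,
which may be checked modulo $p$, gives
$$HH^*(A_N[y_1,y_2])=HH^*(A_N)[y_1,y_2]\otimes\Lambda(\xi_1,\xi_2).$$
Our graphs have no loops, and $\gamma$ does not involve the new variables. So $\mu'_\gamma$ commutes with multiplication by $y_1$ and $y_2$,
and it extends the map defined on $X$. The class $\Phi(\xi_1\xi_2)$ is homogeneous of degree $-1$ in each $y_i$. It therefore equals
$z\xi_1\xi_2$ for some central $z\in A_N$, and $z\equiv1\bmod p$ by \eqref{approx}.

For $a,b\in HH^*(A_N)$, the Leibniz rule gives
$$[[z\xi_1\xi_2,\,y_1a],\,y_2b]\equiv\pm zab\bmod(y_1,y_2).$$
The same formula holds in Poisson cohomology, with $z=1$ and with the same sign. Since $\Phi$ respects brackets, we conclude that
$\Phi(\alpha\beta)=z\Phi(\alpha)\Phi(\beta)$ whenever $\deg\alpha+\deg\beta\leq p-5$. As $z$ is a central unit, $z\Phi$ is the required
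multiplicative isomorphism.
\end{proof}

If $d\leq p-5$, then Theorem \ref{cohomology} describes the whole algebra $HH^*(A/p^NA)$, since both sides vanish in degrees above $d$.
If $\gamma/p$ is symplectic, then the Poisson complex is the de Rham complex of $\OO_N$ with its differential multiplied by $p$. By the Cartier isomorphism, a lift of
Frobenius makes it quasi-isomorphic to the usual de Rham complex, whose cohomology is $W_N\Omega^*_X$ by \cite[III.1]{IR}.
This agrees with the answer in \cite{Ti}.

Finally, Theorem \ref{formality} is not tied to the value $\hbar=p$. For every odd $p$ and every Poisson structure $\pi$ on $\OO$,
the star product $\mu(\hbar\pi)$ converges on the whole $p$-adic disc $v_p(\hbar)>\frac{3p-2}{(p-1)^2}$.

\begin{thebibliography}{BPP}

\bibitem[APS]{APS} A.~Alekseev, M.~Podkopaeva, P.~\v Severa, \emph{On rational Drinfeld associators}, Selecta Math. 17 (2011).

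\bibitem[A]{A} V.~I.~Arnold, \emph{On some topological invariants of algebraic functions}, Trans. Moscow Math. Soc. 21 (1970).

\bibitem[BPP]{BPP} P.~Banks, E.~Panzer, B.~Pym, \emph{Multiple zeta values in deformation quantization}, Invent. Math. 222 (2020).

\bibitem[BK]{BK} R.~Bezrukavnikov, D.~Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BH]{BH} P.~Boavida de Brito, G.~Horel, \emph{On the formality of the little disks operad in positive characteristic}, J. London Math. Soc. 104 (2021).

\bibitem[C]{C} H.~Cartan, \emph{Th\'eories cohomologiques}, Invent. Math. 35 (1976).

\bibitem[Do]{Do} V.~Dolgushev, \emph{A formality quasi-isomorphism for Hochschild cochains over rationals can be constructed recursively}, Int. Math. Res. Not. (2018).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline\QQ/\QQ)$}, Leningrad Math. J. 2 (1991).

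\bibitem[GM]{GM} W.~Goldman, J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[H]{H} G.~Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017).

\bibitem[Ih]{Ih} Y.~Ihara, \emph{On the embedding of $\mathrm{Gal}(\overline\QQ/\QQ)$ into $\widehat{GT}$}, in: The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. 200 (1994).

\bibitem[IR]{IR} L.~Illusie, M.~Raynaud, \emph{Les suites spectrales associ\'ees au complexe de de Rham--Witt}, Publ. Math. IH\'ES 57 (1983).

\bibitem[KS]{KS} H.~Kajiura, J.~Stasheff, \emph{Homotopy algebras inspired by classical open-closed string field theory}, Comm. Math. Phys. 263 (2006).

\bibitem[K]{K} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

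\bibitem[M]{M} S.~Merkulov, \emph{Exotic automorphisms of the Schouten algebra of polyvector fields}, arXiv:0809.2385.

\bibitem[P]{P} D.~Petersen, \emph{Minimal models, GT-action and formality of the little disk operad}, Selecta Math. 20 (2014).

\bibitem[SV]{SV} A.~Stewart, V.~Vologodsky, \emph{On the center of the ring of differential operators on a smooth variety over $\ZZ/p^n\ZZ$}, Compos. Math. 149 (2013).

\bibitem[Ta]{Ta} D.~Tamarkin, \emph{Another proof of M.~Kontsevich formality theorem}, arXiv:math/9803025.

\bibitem[Ti]{Ti} A.~Tikaradze, \emph{Hochschild cohomology of deformation quantizations over $\ZZ/p^n\ZZ$}, arXiv, December 2014.

\bibitem[W]{W} T.~Willwacher, \emph{The homotopy braces formality morphism}, Duke Math. J. 165 (2016).

\end{thebibliography}

\end{document}
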